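\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\swapnumbers
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rmk}[defn]{Remark}
\newtheorem{constr}[defn]{Construction}
\newtheorem{properties}[defn]{Properties}
\newtheorem{para}[defn]{}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem*{thmwn}{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{prop}[defn]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbb G}\renewcommand{\P}{\mathbb P}\newcommand{\W}{\mathbb W}
\newcommand{\sO}{\mathcal O}\newcommand{\sG}{\mathcal G}\newcommand{\bT}{\mathbf T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\fib}{fib}
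\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator*{\colim}{colim}
\newcommand{\THH}{\mathrm{THH}}\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TP}{\mathrm{TP}}\newcommand{\TR}{\mathrm{TR}}
\newcommand{\Th}{\mathrm{TH}}

\begin{document}
\title[Additive Chow Groups and THH]{Additive Chow Groups over Dedekind Domains\\ and\\ Topological Hochschild Homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
R\"ulling identified the additive higher Chow groups of zero cycles over a field with the big de Rham-Witt complex. We compute the additive cycle complexes in all degrees, for every smooth algebra $R$ over a Dedekind domain, mixed characteristic included. They are the graded pieces of the motivic filtration on the truncated big topological restriction homology $\TR^{\langle m\rangle}(R)$. This holds integrally for the strict form of the modulus condition, and for the projective system over all moduli. For the Bloch-Esnault condition with a fixed modulus $m+1$ it holds after inverting $m+1$.

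In particular, there is a spectral sequence from algebraic cycles to topological Hochschild homology, and the Nygaard graded pieces of absolute prismatic cohomology are $p$-completed cycle complexes.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Bloch's higher Chow groups \cite{Bl86} describe the motivic cohomology of a smooth scheme by algebraic cycles. Over a field, the zero cycles give Milnor $K$-theory (\cite{NS89}, \cite{To92}), and the cycles of higher dimension account for the rest of algebraic $K$-theory. Bloch and Esnault \cite{BE03} introduced an additive version of these groups. We recall it, allowing a rational modulus.

Let $R$ be smooth over a Dedekind domain or a field. Put $X=\Spec R$ and $\square=\A^1$, with faces $0$ and $1$, and let $(t,y_1,\dots,y_n)$ be the coordinates on $\G_m\times\square^n$. Let $Z\subset X\times\G_m\times\square^n$ be integral and closed, and let $\nu:\widetilde Z\to X\times\A^1\times(\P^1)^n$ be the normalization of its closure. We say that $Z$ has \emph{rate} $\lambda\in\Q_{>0}$ if
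\begin{equation}\tag{1}\label{mod}
\nu^*(t=0)\le\lambda\sum_{i=1}^n\nu^*(y_i=\infty).
\end{equation}
Consider the cycles of codimension $q$ and rate $\lambda$ which meet all faces properly. Modulo degenerate cycles they form a complex $z^q_\lambda(R)$. The additive Chow groups with modulus $m+1$ are
\[\Th^q(R,n;m)=H_{n-1}\bigl(z^q_{1/(m+1)}(R)\bigr).\]
We also use the complex
\[z^q_{<1/m}(R)=\bigcup_{\lambda<1/m}z^q_\lambda(R),\]
in which the modulus is required to be strictly greater than $m$, instead of at least $m+1$.

For a field $k$ of characteristic $\ne2$, R\"ulling \cite{Ru07} proved
\[\Th^n(k,n;m)\cong\W_m\Omega^{n-1}_k,\]
extending the case $m=1$ treated in \cite{BE03}. Krishna and Park \cite{KP21} generalized this to regular semi-local algebras over a field, and Gupta and Krishna \cite{GK21} related these groups to relative $K$-theory. These results concern the Milnor range $q=n$. The full complexes were introduced by Park \cite{Pa09} and Krishna-Levine \cite{KL08}, with a variant of \eqref{mod}. With \eqref{mod} itself they were studied in \cite{KP12} and \cite{BS19}.

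What do the other cycles compute, and what happens over $\Z$? The de Rham-Witt complex is related to topological restriction homology much as Milnor $K$-theory is related to algebraic $K$-theory (see \cite{He96}). So the natural candidate is the spectrum $\TR^{\langle m\rangle}(R)$ attached to the truncation set $\{1,\dots,m\}$. It has $\pi_0=\W_m(R)$, and $\TR^{\langle1\rangle}=\THH$. It inherits a filtration from the work of Bhatt-Morrow-Scholze \cite{BMS19} and Morin \cite{Mo20}, see \ref{defT}. Our main result is the following.

\begin{thmwn}
Let $R$ be smooth over a Dedekind domain or a field, and let $q,m\ge1$. There is a natural equivalence
\[\rho:z^q_{<1/m}(R)\xrightarrow{\ \simeq\ }\gr^{q-1}\TR^{\langle m\rangle}(R).\]
The induced maps
\[\Th^q(R,n;m)\longrightarrow\pi_{n-1}\gr^{q-1}\TR^{\langle m\rangle}(R)\]
are isomorphisms after inverting $m+1$. As $m$ varies, they form an isomorphism of pro-groups with integral coefficients.
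\end{thmwn}

For example, if $q\ge2$, then $z^q_{<1}(\Z)$ has homology $\Z/(q-1)$ in degree $2q-3$ and no other homology. These are B\"okstedt's groups $\THH_*(\Z)$. Further consequences are listed in \ref{cors}. One case is left open: for a fixed $m$ and a prime $p$ dividing $m+1$, we do not determine the $p$-local part of $\Th^q(R,n;m)$.

The proof first treats the limit of large modulus. There the cycles are those which avoid a large $t$-adic polydisc, and these polydiscs resolve the rings $R[t]/t^M$. This point of view was suggested by the analytic $K$-theory of Kerz-Saito-Tamme \cite{KST19}. An algebraic form of Cauchy's integral formula then leads back to a fixed modulus.

The paper is organized as follows.

In section 1 we define the filtration on $\TR^{\langle m\rangle}$ and decompose it by slopes.

In section 2 we let the Witt vectors act on cycles, as in \cite{KP17}, and deduce Nisnevich descent. Rational moduli were used before by Koizumi-Miyazaki \cite{KM23}.

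In section 3 we construct $\rho$.

In section 4 we prove two moving lemmas over a discrete valuation ring. The first adapts Voevodsky's method of relative curves \cite{Vo00}. The second combines generic projection with Suslin's construction of maps of cubes face by face \cite{Su00}. Perturbations divisible by a high power of the modulus also occur in \cite{Ka21}.

In section 5 we treat large modulus. Here we use the left Kan extension theorem for motivic cohomology, due to Elmanto-Morrow \cite{EM23} over a field and to Bouis \cite{Bo25} in general.

In section 6 we prove the theorem. The appendix lists the facts about cubical objects and motivic cohomology that we use.

\medskip
Throughout, $\Lambda$ is a Dedekind domain or a field, and complexes are indexed homologically. We write $E^q(A)=\Z(q)^{\rm mot}(A)[2q]$ for the shifted motivic complex of a ring $A$ (see \ref{mot}).

\section{Topological Restriction Homology}

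In this section we describe the target of the regulator. The letter $S$ denotes an ind-smooth $\Lambda$-algebra, and $A$ denotes such an algebra or a truncated polynomial algebra over one.

\begin{para}\label{filt}
The spectra $\THH(A)$, $\TC^-(A)$ and $\TP(A)$ carry complete exhaustive multiplicative filtrations, whose $p$-completions are those of \cite{BMS19}. We use the following facts (\cite[Definition 1.1, Theorem 1.2]{Mo20}, see also \cite[\S6.4]{BL22}).
\begin{enumerate}
\item[(a)] The complex $\gr^i\THH(A)$ is $A$-linear. It has a natural finite filtration with quotients $\bigwedge^iL_{A/\Z}[i]$ and $(\bigwedge^{i-j}L_{A/\Z}\otimes^L\Z/j)[i+j-1]$ for $1\le j\le i$.
\item[(b)] The complex $\gr^q\TP(A)$ has a complete Nygaard filtration. Its $i$-th quotient is $\gr^i\THH(A)[2q-2i]$ for $i\ge0$, and its $q$-th step is $\gr^q\TC^-(A)$.
\item[(c)] The complex $\gr^q\TP(A)$ also has a complete filtration whose quotients are shifts of $L\widehat\Omega_{A/\Z}\otimes^L\Z/j$, $j\ge0$.
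\item[(d)] The complex $\gr^q\TC(A)$ of \cite{Bo24} is the fibre of $\varphi-{\rm can}:\gr^q\TC^-(A)\to\prod_p\gr^q\TP(A)^\wedge_p$.
\end{enumerate}
If $A$ is graded by monomials, then $\gr^i\THH(A)$ is the direct sum of its weight components, and $\gr^q\TC^-(A)$, $\gr^q\TP(A)$ are the Nygaard completed sums of theirs. The map ${\rm can}$ preserves weights and $\varphi_p$ multiplies them by $p$ (cf.\ \cite[Remark 3.10]{BM23}).
\end{para}

Let $A$ be $S[t]$ or $S[t]/t^M$, with $t$ in weight one. For $w\ge1$, the weight $w$ part of the derived de Rham complex of $\Z[t]$ or $\Z[t]/t^M$ is perfect over $\Z$. It is rationally acyclic, by contraction with the Euler vector field. Hence (c) shows that $\gr^q\TP(A)_w$ is already profinitely complete.

\begin{defn}\label{defT}
For such a graded ring $A$ and $N\ge1$ we put
\[\bT^q_N(A)=\fib\Bigl(\varphi-{\rm can}:\prod_{w=1}^N\gr^q\TC^-(A)_w\to\prod_{w=1}^N\gr^q\TP(A)_w\Bigr)[-1]\]
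and
\[\gr^{q-1}\TR^{\langle N\rangle}(S)=T^q_N(S)=\bT^q_N(S[t]).\]
\end{defn}

To explain the notation, note that $\THH(S[t])_w=\THH(S)\otimes(S^1/C_w)_+$. Without $\gr^q$, the terms in the two products are therefore $\Sigma\THH(S)^{hC_w}$ and $\Sigma\THH(S)^{tC_w}$, and we obtain the equalizer formula for $\TR^{\langle N\rangle}(S)$ (\cite[II.4]{NS18}, \cite{Mc21}). The $T^q_N(S)$ are the graded pieces of the resulting complete exhaustive filtration.

\begin{properties}\label{propT}\hfill
\begin{enumerate}
\item[(i)] $T^q_N(S)$ has a natural finite filtration with quotients
\[\gr^i\THH(S[t])_w[2(q-1-i)],\qquad 0\le i<q,\quad 1\le w\le N.\]
It commutes with filtered colimits, satisfies \'etale descent, and has homotopy only in degrees $q-1,\dots,2q-2$.
\item[(ii)] $T^q_1(S)\simeq\gr^{q-1}\THH(S)$.
\item[(iii)] The trace maps $E^q(S[t]/t^{N+1},(t))[-1]\to T^q_N(S)$ form a pro-equivalence. Their sources are $(q-1)$-connective.
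\item[(iv)] Suppose that $S$ is graded by monomials with exponents $c\in\Q^n$. Call $c/w$ the \emph{slope} of the weight $(w,c)$. Then $T^q_N(S)$ is the direct sum of its components of the various slopes.
\item[(v)] Let $\alpha=(\alpha_1,\dots,\alpha_n)$ be variables. The total fibre of the cube $I\mapsto T^q_N(S[\alpha]/(\alpha_i)_{i\in I})$ maps isomorphically onto the summand of $T^q_N(S[\alpha^{\pm1}])$ with slopes in $\Q_{>0}^n$. Multiplication by the symbols $\prod_{i\in I}\{\alpha_i\}$ identifies
\[\bigoplus_{I\subset\{1,\dots,n\}}T^{q-|I|}_N(S[\alpha_i:i\notin I])[|I|]\]
with the summand with slopes in $\Q_{\ge0}^n$.
\end{enumerate}
\end{properties}

\begin{proof}
(i) Filter by $w$. Since $\varphi$ raises weights, only ${\rm can}$ survives on the quotients, and \ref{filt}(b) applies. The other assertions follow from \ref{filt}(a), because $L_{S[t]/\Z}$ has Tor amplitude in $[0,1]$.

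(ii) We have $\gr^i\THH(S[t])_1=t\cdot\gr^i\THH(S)\oplus dt\cdot\gr^{i-1}\THH(S)[1]$. The connecting map of the filtration in (i) is Connes' operator. For $i\le q-2$ it cancels $t\cdot\gr^i\THH(S)$ against $dt\cdot\gr^i\THH(S)$. Only $t\cdot\gr^{q-1}\THH(S)$ remains.

(iii) Put $A=S[t]/t^{N+1}$. By \ref{mot}(M1) the source is $\lim_{N'}\bT^q_{N'}(A)$, and the map is the projection to $\bT^q_N(A)=T^q_N(S)$. For $i<q$ the complex $\bigwedge^iL_{A/\Z}$ has weights less than $q(N+1)$. So the source has a finite filtration as in (i), which gives the connectivity. The fibre of the trace map is the part with weights strictly between $N$ and $q(N+1)$. Hence the transition map from level $q(N+1)$ to level $N$ is zero on these fibres.

(iv) Both $\varphi$ and ${\rm can}$ preserve slopes. The sum is direct by (i).

(v) The trace of $\{\alpha_i\}$ has weight zero, as one sees from the coaction $\alpha_i\mapsto u\alpha_i$ and the formula $\{u\alpha_i\}=\{u\}+\{\alpha_i\}$. Its image in $\gr^1\THH$ is $\pm d\log\alpha_i$. By (i) and \ref{filt}(a), both assertions now reduce to the corresponding ones for differential forms on $\Z[\alpha^{\pm1}]$, where they are evident.
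\end{proof}

\section{Cycles with rational Modulus}

In this section we rewrite the modulus condition and prove descent for the cycle complexes. Here $R$ is a regular ring or a flat quasi-finite algebra over one, and $\delta\in R$ is a non-zero divisor. We omit $\delta$ from the notation if $\delta=1$.

\begin{defn}\label{rate}
Let $\lambda_1,\dots,\lambda_n\in\Q_{>0}$. A closed subset $Z$ of $\Spec R[1/\delta]\times\G_m\times\square^n$ has \emph{rates} $(\lambda_i)$ if it lies in the zero set of a polynomial
\begin{equation}\label{g}
g=1+\sum r_{w,c}\,t^wy^c,\qquad r_{w,c}\in R,\quad w\ge1,\quad 0\le c_i\le\lambda_iw.
\end{equation}
Taking all $\lambda_i=\lambda$ and cycles meeting the faces properly, we obtain a complex $z^q_\lambda(R,\delta)$.
\end{defn}

Valuations may have any rank. We write $\|y\|=\max(1,|y|)$.

\begin{lem}\label{val}
$Z$ has rates $(\lambda_i)$ if and only if every point of $Z$ with values in a valued field with $|R|\le1$ satisfies
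\begin{equation}\label{ineq}
|t|\prod_i\|y_i\|^{\lambda_i}\ge1.
\end{equation}
For $\delta=1$ and equal rates, Definition \ref{rate} agrees with \eqref{mod}.
\end{lem}

\begin{proof}
Let $P$ be the $R$-algebra generated by the monomials in \eqref{g}, and let $P_+$ be the ideal they generate. The inequality fails exactly when all these monomials have absolute value less than $1$. This cannot happen at a zero of $g$.

Conversely, we may assume $Z$ integral. If $P_+$ does not generate the unit ideal in the image of $P$ in $k(Z)$, then some valuation ring of $k(Z)$ contains this image and has $P_+$ in its maximal ideal.

Finally, a valuation of $k(Z)$ with $|R|\le1$ and $|t|<1$ has a centre on $\widetilde Z$, so \eqref{mod} implies \eqref{ineq}. The divisorial valuations give the converse.
\end{proof}

For $a\in R$ let $[a]Z$ be the image of $Z\cap\{a\ne0\}$ under $t\mapsto t/a$. It lies in the zero set of $g(at,y)$, which does not meet $\{a=0\}$. So it is closed and has rate $\lambda$, and $[a]$ is an endomorphism of $z^q_\lambda(R,\delta)$.

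For a monic $P\in R[u]$ put $[P]=\pi_*[\bar u]\pi^*$, where $\pi:\Spec R[u]/P\to\Spec R$. Computing at the generic point of a cycle, one finds that $[PP']=[P]+[P']$ and that the polynomial $u$ acts by zero. In the same way, if $\pi$ comes from a finite free $R$-algebra and $b$ is an element of it with characteristic polynomial $\chi_b$, then $\pi_*[b]\pi^*=[\chi_b]$.

\begin{lem}\label{witt}
Suppose $\lambda\ge1/(m+1)$. Up to a homotopy which commutes with flat pull-back, $[u^d+a_1u^{d-1}+\dots+a_d]$ depends only on the class of $1+a_1T+\dots+a_dT^d$ in $\W_m(R)$.
\end{lem}

\begin{proof}
Let $P$ and $P'$ have the same class. Multiplying by powers of $u$, we may assume that they have the same degree. Apply the construction to $P+y_{n+1}(P'-P)$. The roots of this polynomial satisfy $|u|\le\|y_{n+1}\|^{1/(m+1)}$. So the resulting cycles have rate $\lambda$ by \ref{val}, and they give the homotopy.
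\end{proof}

\begin{prop}\label{descent}
Let $R$ be smooth over $\Lambda$. The functor $A\mapsto z^q_\lambda(A,\delta)$ on \'etale $R$-algebras satisfies Nisnevich descent.
\end{prop}

\begin{proof}
Write $z(A)$ for this complex, and choose $m$ as in \ref{witt}. For $f\in A$ we have $z(A_f)=z(A)[[f]^{-1}]$. Indeed, $[f]$ kills the cycles supported in $\{f=0\}$. And if $Z$ is a cycle over $A_f$ with equation $g$, then for large $k$ the polynomial $g(f^kt,y)$ has coefficients in $A$ and is congruent to $1$ modulo $f$.

Let $H(A)$ be the homology of the cone of $z(A)\to z(A_f)$. Every $\xi\in H(A)$ is killed by some $[f]^k$. An element of $\W_m(f^{km}A)$ is a sum of terms $V_i[f^{ki}a]=V_i[a]\cdot[f]^k$. Therefore
\begin{equation}\label{star}
\text{if $[f]^k\xi=0$, then the action of $\W_m(A)$ on $\xi$ factors through $\W_m(A/f^{km})$.}
\end{equation}
By \cite[Proposition 2.3.2]{AHW17} it suffices to show that $H(A)\to H(A')$ is bijective if $A'$ is \'etale over $A$ and $A'/f=A/f$.

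\emph{First case: $A'=A_h$.} Then $H(A')=H(A)[[h]^{-1}]$, and $[h]$ is already invertible on $H(A)$ by \eqref{star}. This proves Zariski descent.

\emph{General case.} By Zariski descent we may assume that $A$ is local and $A'=B_h$, with $B$ finite free over $A$. The map $H(B)\to H(B_h)=H(B)[[h]^{-1}]$ is onto by \eqref{star}, because $B\to B_h/f^K$ is onto for all $K$. The ring $A/f^K=B_h/f^K$ is a direct factor of $B/f^K$. Its idempotent has a lift $b\in B$, which we may take divisible by any given power of $h$.

If $\xi\in H(A)$ and $K$ is large, then $\pi_*[b]\pi^*\xi=[\chi_b]\xi=\xi$ by \eqref{star}. This proves injectivity. Next, $B\otimes_AB_h=B_h\times B''$, and $b\otimes1\equiv(1,0)$ modulo $f^K$. By base change and \eqref{star}, if $\eta\in H(B)$ and $K$ is large, then $\pi_*[b]\eta$ and $\eta$ have the same image in $H(B_h)$. This proves surjectivity.
\end{proof}

\section{The Regulator}

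In this section $R$ is smooth over $\Lambda$. A cycle with rates $(\lambda_i)$ has a class in $T^q_N(R[y_1,\dots,y_n])$. We lift this class to the summand with slopes in $\prod[0,\lambda_i]$, compatibly with all face maps.

\begin{constr}\label{reg}
Choose rational numbers $\lambda_i'>\lambda_i$. Let
\[Q_\circ=R[t,y_1,\dots,y_n][\alpha^r:r\in\Q^n],\]
and let $Q\subset Q_\circ$ be generated over $R$ by
\[t'=t\prod_i\alpha_i^{-\lambda_i'},\qquad b_i=y_i\alpha_i,\qquad \alpha_i^r\quad(r\in\Q_{>0}).\]
Let $\mathfrak a_i\subset Q$ be the ideal generated by the positive powers of $\alpha_i$. Each $Q/\sum_{i\in I}\mathfrak a_i$ is a polynomial ring in $t'$ over an ind-smooth $\Lambda$-algebra.

The grading by the exponent $r$ is a coaction of $\Z[\Q^n]$. Let $Q^\bullet=Q\otimes\Z[\Q^n]^{\otimes\bullet}$ and $Q_\circ^\bullet$ be the associated cosimplicial rings. For a functor $\Psi$, write $\Psi(Q^j;\mathfrak a)$ for the total fibre of the cube $I\mapsto\Psi(Q^j/\sum_{i\in I}\mathfrak a_i)$. We put
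\[T^q_N(R,n)_{<\lambda'}=\lim_{j\in\Delta}\bT^q_N(Q^j;\mathfrak a).\]
The substitutions $\alpha_i=1$, $b_i\in\{0,1\}$ make this a precubical object.

We compute it. The ring $Q_\circ^\bullet$ is the \v Cech conerve of $R[t,y]\to Q_\circ$, and this map has a retraction. Hence $\lim\bT^q_N(Q_\circ^\bullet)=T^q_N(R[y])$. Grade $Q^j_\circ$ by the exponents $(w,c,r)$ of $t^wy^c\alpha^r$ in the first tensor factor. The cosimplicial maps and the augmentation preserve this grading. By \ref{propT}(v), $\bT^q_N(Q^j;\mathfrak a)$ is the summand of $\bT^q_N(Q^j_\circ)$ where
\[r_i-c_i+\lambda_i'w>0\quad\text{for all }i.\]
A retract of a limit diagram is a limit diagram, and $r=0$ on $R[t,y]$. So $T^q_N(R,n)_{<\lambda'}$ is the summand of $T^q_N(R[y])$ with slopes in $\prod[0,\lambda_i')$.

Now let $g$ be as in \eqref{g}. Its image in $Q$ is congruent to $1$ modulo $t'$ and modulo each $\mathfrak a_i$. Excision, homotopy invariance and the trace give natural maps
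\begin{align*}
E^q_{V(g)}(X\times\G_m\times\square^n)\to E^q_{V(g)}(Q^j)&\to E^q(Q^j,(t'^{N+1});\mathfrak a)\\
&\simeq E^q(Q^j/t'^{N+1},(t');\mathfrak a)[-1]\to\bT^q_N(Q^j;\mathfrak a).
\end{align*}
We compose with the cycle class \ref{mot}(M2), and pass to the colimit over $g$ and the limit over $j$.

Finally, the rings $Q$ decrease as $\lambda'$ decreases to $\lambda$, and for fixed $N$ the objects $T^q_N(R,n)_{<\lambda'}$ stabilize. Denote their limit by $T^q_N(R,n)_{\le\lambda}$. It is the summand of $T^q_N(R[y])$ with slopes in $\prod[0,\lambda_i]$. We have constructed a precubical map $\rho$ from the cycles with rates $(\lambda_i)$ to $T^q_N(R,\bullet)_{\le\lambda}$. It is natural in $R$, $N$ and the rates.

If $\lambda<1/N$, only the slope $0$ occurs. Then the target is constant, and we obtain
\[\rho:z^q_\lambda(R)\longrightarrow T^q_N(R).\]
\end{constr}

\begin{rmk}\label{compat}
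We need two compatibilities.

(i) A cycle on $\square^n\times\square^l$ over $R$ is also a cycle on $\square^l$ over $R[y_1,\dots,y_n]$. Its two regulators agree after the inclusion of the summand. To see this, invert $\alpha_1,\dots,\alpha_n$ in the construction.

(ii) Let $M\ge1$ and $z_i=t^My_i$. Put
\[\sG^q_M(R,\delta)_n=\colim_{g\in R[t,z]}E^q_{V(1+tg)}(\Spec R[1/\delta]\times\G_m\times\square^n).\]
Let $\tilde z^q_M(R,\delta)\subset z^q_{1/M}(R,\delta)$ consist of the cycles with such supports. In degree $n$ it contains $z^q_\eps(R,\delta)$ as soon as $nM\eps<1$. So the two projective systems are isomorphic in each degree. For $\delta=1$, forgetting supports gives a map
\[\kappa:\sG^q_M(R)_n\to E^q(R[t,z],(t^M,z))\simeq E^q(R[t]/t^M,(t))[-1]\]
to a constant cubical object.

For $N<M$, the map $\rho$ on $\tilde z^q_M(R)$ is the composite of the cycle class, $\kappa$ and the trace. Indeed, for $\lambda'>1/M$ the ring $R[t,z]$ is contained in $Q$. The ideal $(t,z)$ maps into every $\mathfrak a_i$, and $(t^M,z)$ maps into $(t'^{N+1})$. So the maps in \ref{reg} factor through $\kappa$, and for $n=0$ the remaining map is the trace. In particular, for large modulus, $\rho$ commutes with rescaling $t$ by a unit of $R$.
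\end{rmk}

\section{Two Moving Lemmas}

In this section $\Lambda$ is a field or a discrete valuation ring, with infinite residue field. Let $R$ be the local ring of $\A^d_\Lambda=\Spec\Lambda[x]$ at a closed point $x_0$ of the closed fibre. Fix $0\ne\delta\in\Lambda[x]$, put $f=t\delta$, and fix a \emph{level} $M\ge1$.

The \emph{faces} of $\Spec\Lambda[x,t,z_1,\dots,z_n]$ are given by equations $z_i=0$ or $z_i=t^M$, at most one for each $i$. Let $O_n$ be the local ring at $o=(x_0,0,0)$, and let $O_n^h$ be its henselization along $J=(t,z)$. Put
\[Y_n=\Spec R[t,z][1/f]=Y_0\times\square^n,\qquad U_n=\Spec O_n[1/f],\qquad U_n^h=\Spec O_n^h[1/f].\]
We use $U_n^h$ only when $\delta=1$. The cycles which meet the faces properly form complexes $z^q(Y_\bullet)$, $z^q(U_\bullet)$ and $z^q(U^h_\bullet)$. The transition map from level $M+1$ to level $M$ is $z_i\mapsto tz_i$. Notice that it sends $J$ into $(t)$.

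\begin{prop}\label{move1}
The cycle class maps $z^q(U_\bullet)\to\Tot E^q(U_\bullet)$ and $z^q(U^h_\bullet)\to\Tot E^q(U^h_\bullet)$ are equivalences.
\end{prop}

\begin{proof}
Write $O_n$ and $U_n$ in both cases. Let $K_{n,j}$ be the group of cycles on $U_n\times\square^j$ which meet all faces properly. Let $s$ be a coordinate of $\square^j$. Pull-back along $s\mapsto y_{n+1}s$ is a homotopy, in the direction of $n$, between the identity and restriction to $s=0$. Hence $z^q(U_\bullet)\simeq\Tot K$. Similarly $\Tot E^q(U_\bullet)\simeq\Tot E^q(U_\bullet\times\square^\bullet)$. By \ref{mot}(M2) it remains to show that, for fixed $n$, the inclusion of $K_{n,\bullet}$ in Bloch's complex $z^q(U_n,\bullet)$ is a quasi-isomorphism.

Let $K^{(i)}\subset z^q(U_n,\bullet)$ be defined by proper intersection with the faces involving only $y_1,\dots,y_i$ and the coordinates of $\square^j$. We show that $K^{(i-1)}/K^{(i)}$ is acyclic.

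Take finitely many integral cycles in $K^{(i-1)}$, together with the components of their faces. Let $B\cong O_{n-1}$ be the ring in the variables other than $z_i$. The cycles extend, in the same good position, to $C[1/f]$, where $C$ is a connected \'etale neighbourhood of the zero section $\sigma$ of $\A^1_B$.

\emph{After shrinking $C$ around $o$, there is a projective $B$-scheme $\overline C\supset C$ with $C_\infty=\overline C\setminus C$ finite over $B$.} To see this, let $\widetilde C$ be the normalization of $\P^1_B$ in $C$. The maps $H^1(\widetilde C,\sO(k\sigma))\to H^1(\widetilde C,\sO((k+1)\sigma))$ are surjective, hence bijective for large $k$. So for large $k$ there is $\phi:\widetilde C\to\P^1_B$ with $\phi^{-1}(\infty)=k\sigma$. Let $\overline C$ be its Stein factorization, which is isomorphic to $\widetilde C$ near $o$. Every curve in the closed fibre of $\overline C$ meets $\phi^{-1}(\infty)$, and so contains $o$. This proves the claim.

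On $\overline C\times_B\Spec O_n$ we have the graph $\Delta$ of $\Spec O_n\to C$, with equation $\gamma\in H^0(\sO(\Delta))$. Let $\sO(1)$ be sufficiently ample on $\overline C$. Choose a section $a$ of $\sO(1)$ which is invertible on $C_\infty$, and a section $b$ of $\sO(1)(\Delta)$ which vanishes on $C_\infty$. The divisor
\[\Gamma=\{\gamma a+sb=0\}\subset C\times_B\Spec O_n\times\square\]
is finite over $\Spec O_n\times\square$. The sections vanishing on $C_\infty$ generate over $C$, and the residue field of $\Lambda$ is infinite. So we can arrange that $a$, $b$ and $\gamma a+b$ are non-zero at any finite set of points over $C$. We do this for the generic points of the intersections of the $W\times_BU_n$ with all faces, where $W$ runs through our cycles.

These intersections have codimension $q$. Indeed, $W$ is in good position with respect to the relevant faces of $B$, and each face of $U_n$ is flat over the corresponding face of $B$. Intersecting $W\times_BU_n\times\square$ with $\Gamma$ and pushing forward therefore gives a cycle $H(W)\in K^{(i-1)}$. Its face $s=1$ lies in $K^{(i)}$. Its face $s=0$ is $W$ plus an element of $K^{(i)}$. If $W\in K^{(i)}$, then $H(W)\in K^{(i)}$. So $H$ contracts the given subcomplex inside $K^{(i-1)}/K^{(i)}$.
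\end{proof}

The closure in $Y_n$ of a cycle on $U_n$ need not meet the faces properly, and a cycle on $U_n^h$ need not come from $U_n$. We correct both defects by small perturbations.

Let $C$ be a local scheme, essentially \'etale over $\Spec O_n$, with $\sO_C/f=O_n/f$. For a tuple $h=(h_0,\dots,h_n,h_1',\dots,h_d')$ of elements of $f^2\sO_C$, define $\theta=\theta_h:C\to\Spec O_n$ by
\[t\mapsto t(1+h_0),\qquad z_i\mapsto(1+h_0)^Mz_i\bigl(1+(t^M-z_i)h_i\bigr),\qquad x_k\mapsto x_k+h_k'.\]
This map is essentially \'etale. It multiplies each of $f$, $z_i$ and $t^M-z_i$ by a unit. So it preserves the faces $C_F$, and its restriction to $C_F$ depends only on $h|_{C_F}$.

We call a closed subset $V\subset C$ \emph{embedded} if $\theta^*:O_n\to\sO_V$ is finite. It is then surjective, being unramified with trivial residue field extension. We say that $\theta$ is \emph{good on $(V,F)$} if $V\cap C_F$ is embedded and the closure of $\theta(V\cap C_F)\cap U_n$ in $Y_n$ meets every face $G\subset F$ in codimension at least $q$.

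\begin{lem}\label{perturb}
Let $q\ge2$. Suppose that $V\cap C_F$ has codimension at least $q$ in $C_F$ outside $\{f=0\}$.
\begin{enumerate}
\item[(i)] If $\theta$ is good on $(V,G)$ for all proper faces $G$ of $F$, then $h$ can be changed so that $\theta$ is good on $(V,F)$.
\item[(ii)] Suppose that $V\cap C_G$ is embedded for all proper faces $G$ of $F$, and let $V_0\subset C$ be embedded. Then $h$ can be changed, keeping $h|_{V_0}$, so that $V\cap C_F$ is embedded.
\end{enumerate}
In both cases $h$ is unchanged on every face not containing $F$.
\end{lem}

\begin{proof}
Replace $V$ by the reduced scheme $V\cap C_F$, and put $V_0=\emptyset$ in (i). Let $\beta$ be the product of $f^2$ with all those functions $z_i$, $t^M-z_i$ which do not vanish identically on $F$. It vanishes on every face not containing $F$. Put $\mathfrak b=\beta^2I(V_0)\sO_V$. The zero set of $\mathfrak b$ is the intersection of $V$ with the union of $V_0$, $\{f=0\}$ and the proper faces of $F$. So $\sO_V/\mathfrak b$ is finite over $O_n$.

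The face $F$ is an affine space $\A^r_\Lambda$, with coordinates $x$, $t$ and the free $z_i$. Solving the formulas for $\theta$, first for $h_0$ and then for the $h_i$, one sees that any change of the coordinates of $\theta|_V$ by elements of $\mathfrak b$ is realized by a change of $h$ by elements of $\beta I(V_0)$. We construct such a change.

Choose a reduced projective $\Lambda$-scheme $\overline V$ with local ring $\sO_V$ at a point $o$, with all components passing through $o$, and such that $\theta$ extends to
\[\theta=(s_0:\dots:s_r):\overline V\to\P^r_\Lambda.\]
Let $\mathcal I$ be the ideal of the schematic closure $D$ of $\Spec\sO_V/\mathfrak b$. Since $\sO_V/\mathfrak b$ is finite over $O_n$, the valuative criterion gives $\theta^{-1}(o)\cap D=\{o\}$.

Choose a line bundle $\mathcal L$ such that $\mathcal I\otimes\mathcal L$ is globally generated, and a section $\eta$ of $\mathcal L$ with $\eta(o)\ne0$. Let $\widetilde V$ be the blow-up of $\mathcal I+(\eta)$. It is an isomorphism near $o$. For general sections $r_0,\dots,r_r$ of $\mathcal I\otimes\mathcal L\otimes\theta^*\sO(1)$, consider on $\widetilde V$
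\[\theta'=(s_0\eta+r_0:\dots:s_r\eta+r_r),\]
where all sections are divided by the equation of the exceptional divisor. Near $o$ we have $\theta'\equiv\theta$ modulo $\mathfrak b$.

Let $\widetilde D\subset\widetilde V$ be the common zero locus of all possible $r_j$, after this division. On $\widetilde D$ the divided section $\eta$ is invertible. So $\theta'=\theta$ there, and $\widetilde D$ maps into $D$.

On $\widetilde V\setminus\widetilde D$ the possible $r_j$ generate the line bundle. So the usual dimension count applies in each fibre over $\Lambda$: for general $(r_j)$, the locus where $(s_j\eta+r_j)_j$ lies in a given cone of codimension $c$ has codimension at least $c$. The residue field being infinite, we can satisfy finitely many such conditions in both fibres at once.

The components of $V$ inside $\{f=0\}$ lie in $D$. Hence the generic fibre of $\widetilde V\setminus\widetilde D$ has dimension at most $r-q$, and the closed fibre has dimension at most $r-q+1<r$. It follows that $\theta'$ is a morphism, that $\theta'(\widetilde V\setminus\widetilde D)$ does not contain $o$, and that it meets each face $G\subset F$ in codimension at least $q$.

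Thus $\theta'^{-1}(o)=\{o\}$. Since $\theta'$ is proper, $V$ is embedded by $\theta'$. The closure of $\theta'(V)$ is contained in $\theta(D)\cup\theta'(\widetilde V\setminus\widetilde D)$. In case (i) the first set meets the faces of $Y_n$ in the required codimension by hypothesis, and we are done.
\end{proof}

\begin{prop}\label{move2}
Let $q\ge2$. Let $\mathcal Q_M$ be the cokernel of $z^q(Y_\bullet)\to z^q(U_\bullet)$, or of $z^q(Y_\bullet)\to z^q(U_\bullet^h)$, at level $M$. For every $n$ there is an integer $k$, depending only on $n$, such that $H_n(\mathcal Q_{kM})\to H_n(\mathcal Q_M)$ is zero.
\end{prop}

\begin{proof}
Call a cycle \emph{global} if it comes from $z^q(Y_\bullet)$. The multiplication $(y_i,y_{i+1})\mapsto y_iy_{i+1}$ induces a pull-back from level $2M$ to level $M$. So $(\mathcal Q_M)_M$ comes from an extended cubical pro-group, and \ref{cubes} applies. The formulas in that normalization lemma are universal, so the loss of level is bounded in terms of $n$.

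It is therefore enough to consider a cycle $W$ in degree $n$, at level $M+1$, whose restriction $W_F$ to every face $F$ of codimension one is global. We show that it becomes a boundary in $\mathcal Q_M$.

At level $M$ the cycle $W$ is defined on a scheme $C$ as above, because $J$ maps into $(t)$. In the non-henselian case $C=\Spec O_n$. We claim that there is a similar scheme $C'$ over $\Spec O_{n+1}$ whose bottom face $z_{n+1}=0$ is $\Spec O_n$ and whose top face $z_{n+1}=t^M$ is $C$. In the non-henselian case take $C'=\Spec O_{n+1}$. Otherwise write $\sO_C$ as a localization of $O_n[u]/P$. After translating $u$ we may assume that $u\in t^{M+1}\sO_C$, so that $P(0)\in t^{M+1}O_n$. Then the equation $P(u)=(1-y_{n+1})P(0)$ defines $C'$.

Let $V\subset C$ be the closure of the support of $W$. Let $V'\subset\Spec O_n$ be the closure of the union of the supports of the $W_F$. Let $V_0\subset C'$ be the union of $V$, placed in the top face, and of the preimage of $V'$.

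For $h=0$, the map $\theta$ is good on $(V_0,G)$ for all faces $G$ of the bottom, because the $W_F$ are global. We apply \ref{perturb}(i) to the other proper faces of the $(n+1)$-cube, in order of increasing dimension. Then $\theta$ is good on $(V_0,F)$ for all proper faces $F$, and $h$ is still zero on the bottom. In particular $V_0$ is embedded.

In the henselian case, $\theta$ induces an automorphism of $\Spec O^h_{n+1}$, since it is essentially \'etale and the identity modulo $J$. In the other case we apply \ref{perturb}(ii) face by face, keeping $V_0$ and the bottom fixed, so that the preimage of $V$ in $C'$ becomes embedded.

In both cases $\Xi=\theta_*({\rm pr}^*W)$ is a cycle in degree $n+1$ which meets the faces properly. Its bottom face is $W$. Its other faces of codimension one are supported in $\theta(V_0)$, so they are global. Hence $W=\pm\partial\Xi$ in $\mathcal Q_M$.
\end{proof}

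\section{Large Modulus}

In this section we compute the cycle complexes in the limit $\eps\to0$, on open subsets of affine space. The ring $\Lambda$ is as in section 4.

\begin{prop}\label{local}
Let $R$ be a local ring of $\A^d_\Lambda$ and $0\ne\delta\in\Lambda[x]$. The maps
\[\tilde z^q_M(R,\delta)\to\Tot\sG^q_M(R,\delta),\qquad \kappa:\Tot\sG^q_M(R)\to E^q(R[t]/t^M,(t))[-1]\]
are pro-equivalences, uniformly in $R$.
\end{prop}

\begin{proof}
After localizing $\Lambda$ and absorbing some coordinates into it, we may assume that $R$ is as in section 4. All changes of level below are independent of $R$. For $q\le0$ everything vanishes.

The transition maps send $J$ into $(t)$. So the pro-rings $O_n$ and $O_n^h$ are isomorphic to the localization and the henselization of $R[t,z]$ along $(t)$. It follows that, as pro-objects,
\[\tilde z^q_M(R,\delta)=\ker\bigl(z^q(Y_\bullet)\to z^q(U_\bullet)\bigr),\qquad \sG^q_M(R,\delta)_n=\fib\bigl(E^q(Y_n)\to E^q(U_n)\bigr).\]
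For $q\ge2$ the first assertion now follows from \ref{move1}, \ref{move2} and \ref{mot}(M2). For $q=1$ it holds termwise, because the supports $V(1+tg)$ are divisors which meet all faces properly.

Now let $\delta=1$ and $A_M=R[t]/t^M$. By excision, $\sG^q_M(R)_n$ is pro-equivalent to the fibre of $E^q(R)\to E^q(O_n)$. So we must show that $\Tot E^q(O_\bullet)\to E^q(A_M)$ is a pro-equivalence.

\emph{First case: $q\ge2$.} By \ref{move2}, the map $z^q(U_\bullet)\to z^q(U^h_\bullet)$ is a pro-equivalence. By \ref{move1} and Nisnevich excision along $t=0$, so is $\Tot E^q(O_\bullet)\to\Tot E^q(O^h_\bullet)$.

The complexes $E^q(O_n^h)$ and $E^q(A_M)$ are $q$-connective, by \ref{mot}(M2) and \ref{propT}(iii). By \ref{mot}(M3), each is therefore the derived tensor product, over the category of smooth $\Z$-algebras $P$, of $E^q(P)$ with $\Z[\Hom(P,-)]$. As $E^q(P)$ is connective, it suffices to show that the transition from level $2M$ to level $M$ kills the homology of the cone of
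\[\Z[\Hom(P,O^h_\bullet)]\to\Z[\Hom(P,A_M)],\]
for every $P$.

Let $\mathfrak c_n=(t^M,z)$ be the kernel of $O_n^h\to A_M$. It is a henselian ideal. Given a point $P\to A_{2M}$, choose \'etale coordinates on $P$ near it. They identify the set of its lifts with the cubical set $\mathfrak c_\bullet^{\,r}$, compatibly at both levels. Multiplication by $y_{n+1}$ maps $\mathfrak c_n$ at level $2M$ into $\mathfrak c_{n+1}$ at level $M$. This is a homotopy from the transition map to a constant map, as required.

\emph{Second case: $q=1$.} Here $E^1(O_n)=O_n^\times[1]$ and $E^1(A_M)=A_M^\times[1]$. We need that the cubical group $1+(t^M,z)O_\bullet$ is pro-acyclic. By \ref{cubes} we may represent a class by an element $1+a$ all of whose faces are $1$. At half the level it is, up to sign, the boundary of $1+y_{n+1}a$.
\end{proof}

\begin{thm}\label{pro}
Let $\Spec S$ be an affine open subset of $\A^d_\Lambda$. Let $\eps\to0$ and $N\to\infty$, with $\eps<1/N$.
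\begin{enumerate}
\item[(i)] $\rho:z^q_\eps(S)\to T^q_N(S)$ is a pro-equivalence.
\item[(ii)] The composite
\[H_*z^q_\eps(S[\alpha_1,\dots,\alpha_n],\alpha_1\cdots\alpha_n)\to H_*z^q_\eps(S[\alpha^{\pm1}])\xrightarrow{\rho}\pi_*T^q_N(S[\alpha^{\pm1}])\]
is a pro-isomorphism onto the summand with slopes in $\Q^n_{\ge0}$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\mathbf G^q(S,\delta)$ be the pro-object $R\Gamma_{\rm Zar}(\Spec S,\Tot\sG^q_M(-,\delta))$. The pro-equivalences in \ref{local} are uniform, and the cohomological dimension is finite. Together with \ref{descent} and \ref{compat}(ii) they give $z^q_\eps(S,\delta)\simeq\mathbf G^q(S,\delta)$. With \ref{propT}(iii) they give $\mathbf G^q(S)\simeq T^q_N(S)$. The composite is $\rho$, by \ref{compat}(ii). This proves (i).

For (ii) put $\delta=\alpha_1\cdots\alpha_n$ and $\delta'=\delta/\alpha_n$. The cone of $\sG^q_M(-,\delta')\to\sG^q_M(-,\delta)$ has zero stalks outside $\{\alpha_n=0\}$. At a local ring $R$ on this divisor, the Gysin sequence identifies each of its terms with that of $\sG^{q-1}_M(R/\alpha_n,\delta')[1]$. The inverse of this identification is $\xi\mapsto\{\alpha_n\}\cdot{\rm pr}^*\xi$, which is a cubical map and is defined globally. Therefore
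\[\mathbf G^q(S[\alpha],\delta)\simeq\mathbf G^q(S[\alpha],\delta')\oplus\mathbf G^{q-1}(S[\alpha_1,\dots,\alpha_{n-1}],\delta')[1].\]
By induction, multiplication by symbols identifies $\mathbf G^q(S[\alpha],\delta)$ with
\[\bigoplus_I\mathbf G^{q-|I|}(S[\alpha_i:i\notin I])[|I|].\]
Both $\kappa$ and the trace commute with multiplication by symbols. So (ii) follows from (i) and \ref{propT}(v).
\end{proof}

\section{Additive Chow Groups with fixed Modulus}

In this section we prove the main theorem. Fix $m\ge1$ and $\lambda=k/e$ with $1/(m+1)\le\lambda<1/m$. Until \ref{main}, $\Lambda$ and $S$ are as in \ref{pro}.

For $0<\eps\le\lambda$, let $D_\eps(n)$ be the following complex. In degree $l$ it consists of the codimension $q$ cycles on $\Spec S\times\G_m\times\square^n\times\square^l$ which meet the faces of $\square^l$ properly, have rate $\lambda$ in the coordinates $y_i$ of $\square^n$, and have rate $\eps$ in the coordinates $s_j$ of $\square^l$. Let $D'_\eps(n)$ be the subcomplex of cycles which meet all faces properly.

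Define $L_\eps(n)$ like $D_\eps(n)$, but with $\square^n$ replaced by $\G_m^n$ and with negative powers of the $y_i$ allowed in \eqref{g}. As in \ref{val}, this means that \eqref{ineq} is imposed only where all $|y_i|\ge1$.

\begin{lem}\label{formal}
The maps $z^q_\lambda(S)\to\Tot D'_\eps(\bullet)$ and $D'_\eps(n)\to D_\eps(n)$ are quasi-isomorphisms.
\end{lem}

\begin{proof}
For the first map we use the homotopy $s_j\mapsto y_{n+1}s_j$, as in \ref{move1}. It preserves the rates because $\eps\le\lambda$.

For the second we treat one coordinate $y_i$ at a time, again as in \ref{move1}. Take $M\ge1/\eps$ and a general unit $u\in\Lambda$, and pull back along
\[y_i\mapsto y_i+ut^Ms_{l+1}.\]
At a point where \eqref{ineq} fails we have $|t^Ms_{l+1}|\le1$, so $\|y_i\|$ is unchanged. Hence the rates are preserved. For any given finite set of cycles, the end $s_{l+1}=1$ meets the faces $y_i=0,1$ properly, since $u$ is general. Moreover the homotopy preserves good position with respect to these faces.
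\end{proof}

The next lemma plays the role of Cauchy's formula: it recovers a class on a disc from its restriction to an annulus. Correspondences of this kind were used by Voevodsky for open subsets of the line \cite{Vo00}.

\begin{lem}\label{cauchy}\hfill
\begin{enumerate}
\item[(i)] $H_*D_\eps(n)\to H_*L_\eps(n)$ is injective.
\item[(ii)] A class in $H_*z^q_\eps(S[y])$ comes from $H_*D_\eps(n)$ if its restriction to $S[y^{\pm1}]$ comes from $H_*L_\eps(n)$.
\end{enumerate}
\end{lem}

\begin{proof}
For a large integer $K$ put
\[\Phi=v^{2K}+yv^K+1,\qquad \Gamma_s=(v-y)\Phi+s(1+y).\]
Both polynomials are monic in $v$. As polynomials in $y$, their coefficients generate the unit ideal. So their zero schemes are finite flat over the $(y,s)$-plane and flat quasi-finite over the $(v,s)$-plane. Pull-back followed by push-forward turns cycles in the coordinate $v$ into cycles in the coordinate $y$, and preserves good position. We denote these operators by $\Phi^*$ and $\Gamma_s^*$.

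The ultrametric inequality gives the following bounds for the roots:
\begin{align*}
|v|&\le\max(\|y\|,\|s\|^{1/2K})&&\text{if }\Gamma_s=0,\\
\|y\|^{-2/K}\le|v|&\le\|y\|&&\text{if }\Phi=0\text{ or }\Gamma_1=0.
\end{align*}
For the lower bound, note that $\Gamma_1=(v-y)(v^K+y)v^K+v+1$.

By the first bound, $\Gamma_s^*$ is a homotopy on $D_\eps(n)$ as soon as $K\ge\lambda/2\eps$. Since $\Gamma_0=(v-y)\Phi$, it shows that $\Gamma_1^*-\Phi^*$ is homotopic to the identity. Let $\Pi_K$ be the product of the operators $\Gamma_1^*-\Phi^*$ in all $n$ variables. It is homotopic to the identity on $D_\eps(n)$.

The polynomials $\Phi$ and $\Gamma_1$ have constant term $1$ in $v$. So $\Pi_K$ factors through restriction to $\G_m^n$. Let a cycle in $L_\eps(n)$ be given. The exponents in its equation satisfy $-aw\le c_i\le\lambda w$ for some $a$. If $K\ge2a/\lambda$, the second bound gives $|v_i^{c_i}|\le\|y_i\|^{\lambda w}$. Hence $\Pi_K$ maps this cycle into $D_\eps(n)$.

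For (i), suppose that $\xi\in D_\eps(n)$ is closed and restricts to $\partial\eta$ in $L_\eps(n)$. For large $K$, the cycle $\xi$ is homologous to $\Pi_K\xi=\partial\Pi_K\eta$ in $D_\eps(n)$.

For (ii), observe that $z^q_\eps(S[y])$ and $z^q_\eps(S[y^{\pm1}])$ are the unions of the complexes $D_\eps(n)$ and $L_\eps(n)$ over all rates $\lambda$. The bounds above hold for every rate. Suppose $\xi\in z^q_\eps(S[y])$ restricts to $\xi'+\partial\eta$, with $\xi'$ closed in $L_\eps(n)$. Then for large $K$ the cycle $\xi$ is homologous to $\Pi_K\xi'\in D_\eps(n)$.
\end{proof}

\begin{prop}\label{termwise}
After inverting $e$, the regulator $D'_\eps(n)\to T^q_N(S,n)_{\le\lambda}$ is a pro-equivalence as $\eps\to0$ and $N\to\infty$.
\end{prop}

\begin{proof}
The map comes from \ref{reg}; for $\eps<1/N$ its target is constant in the direction of $l$. We work with pro-groups and invert $e$. By \ref{formal}, \ref{compat}(i) and \ref{pro}(i), we must show that
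\[H_*D_\eps(n)\longrightarrow H_*z^q_\eps(S[y])\cong\pi_*T^q_N(S[y])\]
is injective, and that its image contains the summand with slopes in $[0,\lambda]^n$.

Let $\pi$ be the finite flat map of tori, of degree $e^n$, given by
\[y_i=\alpha_i^{-e},\qquad t=t'\prod_i\alpha_i^k.\]
It transforms $t^wy^c$ into $t'^w\prod\alpha_i^{kw-ec_i}$. By \ref{val} it induces maps
\[\pi^*:L_\eps(n)\rightleftarrows z^q_\eps(S[\alpha],\alpha_1\cdots\alpha_n):\pi_*,\]
and $\pi_*\pi^*=e^n$. By \ref{cauchy}(i) and \ref{pro}(ii), the composite
\[H_*D_\eps(n)\to H_*L_\eps(n)\to H_*z^q_\eps(S[\alpha],\alpha_1\cdots\alpha_n)\to H_*z^q_\eps(S[\alpha^{\pm1}])\]
is injective. It factors through $H_*z^q_\eps(S[y])$, which proves the injectivity.

Now let $\xi\in H_*z^q_\eps(S[y])$ have slopes in $[0,\lambda]^n$. By \ref{compat}(ii), $\pi^*\xi$ has slopes in $\Q_{\ge0}^n$. By \ref{pro}(ii) it comes from $z^q_\eps(S[\alpha],\alpha_1\cdots\alpha_n)$. Applying $\pi_*$, we see that the restriction of $e^n\xi$ comes from $L_\eps(n)$. We conclude by \ref{cauchy}(ii).
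\end{proof}

\begin{lem}\label{trunc}
For $N\ge m$ the map
\[\Tot T^q_N(S,\bullet)_{\le\lambda}\to\Tot T^q_m(S,\bullet)_{\le\lambda}\simeq T^q_m(S)\]
is an equivalence.
\end{lem}

\begin{proof}
By \ref{propT}(i), the fibre has a finite filtration by totalizations of precubical objects with homotopy groups
\[n\mapsto\bigoplus_{0\le c_j\le\lambda w}\pi_*\gr^i\THH(S[t,y_1,\dots,y_n])_{(w,c)},\qquad m<w\le N.\]
These are cubical subgroups of $\pi_*\gr^i\THH(S[t,y])$. We have $\lambda w\ge1$, so multiplication by $y_{n+1}$ maps the $n$-th group into the $(n+1)$-st. This is a contracting homotopy.
\end{proof}

We can now prove our main result.

\begin{thm}\label{main}
Let $R$ be smooth over a Dedekind domain or a field, and let $q,m\ge1$.
\begin{enumerate}
\item[(i)] If $\lambda=k/e$ and $1/(m+1)\le\lambda<1/m$, then $\rho:z^q_\lambda(R)\to T^q_m(R)$ is an equivalence after inverting $e$.
\item[(ii)] $\rho:z^q_{<1/m}(R)\to T^q_m(R)$ is an equivalence.
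\item[(iii)] The maps $\rho:z^q_{1/(m+1)}(R)\to T^q_m(R)$ form a pro-equivalence.
\end{enumerate}
\end{thm}

\begin{proof}
(i) Let $\mathcal K$ be the cone of $\rho[1/e]$. By \ref{descent} and \ref{propT}(i) it is a Nisnevich sheaf on $X=\Spec R$. It commutes with filtered colimits along \'etale maps, and it does not depend on the base $\Lambda$.

\emph{First case: $\Lambda$ is local with infinite residue field, and $X$ is open in $\A^d_\Lambda$.} Then $\rho$ is the composite
\[z^q_\lambda(R)\to\Tot D'_\eps(\bullet)\to\Tot T^q_N(R,\bullet)_{\le\lambda}\to T^q_m(R).\]
The outer maps are equivalences by \ref{formal} and \ref{trunc}. The middle map is a pro-equivalence after inverting $e$, by \ref{termwise}. Since the two ends are constant pro-objects, $\mathcal K(R)=0$.

\emph{Second case: $\Lambda$ is henselian local with finite residue field, and $X$ is open in $\A^d_\Lambda$.} Let $\ell$ be a prime and $\Lambda_j$ the unramified extension of degree $\ell^j$. Both complexes satisfy Galois descent for $\Lambda_j/\Lambda$ after inverting $\ell$. So $\pi_*\mathcal K(R)[1/\ell]$ injects into $\pi_*\mathcal K(R\otimes_\Lambda\bigcup_j\Lambda_j)[1/\ell]$, which vanishes by the first case. Using two primes $\ell$ we obtain $\mathcal K(R)=0$.

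\emph{General case.} By the coniveau filtration, it suffices to show that the local cohomology of $\mathcal K$ at each point $x\in X$ vanishes. This local cohomology depends only on the henselization $\sO^h_{X,x}$. It vanishes at all points of the affine spaces in the first two cases. So it is enough to identify $\sO^h_{X,x}$ with a henselian local ring of such an affine space. This is the usual argument of Lindel's lemma.

Localize $\Lambda$ at the image of $x$, and choose \'etale coordinates near $x$. Some of them form a transcendence basis of $k(x)$ over the residue field. We absorb these into $\Lambda$, and then henselize $\Lambda$. Now $x$ is a closed point of the closed fibre. If no coordinates are left, we take $\sO^h_{X,x}$ as the base. Otherwise let $x_1,\dots,x_d$ be the remaining coordinates. It suffices to change $x_1$ so that they remain \'etale and generate $k(x)$.

The field $k(x)$ is separable over the subfield generated by the $x_i$. If the residue field of $\Lambda$ is infinite, let $a$ lift a generator of this extension, and replace $x_1$ by $x_1+ua$ for a general $u\in\Lambda$. If it is finite, replace $x_1$ by a lift of a generator of $k(x)$ which has the same differential at $x$ as $x_1$. This proves (i).

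(ii) For a prime $p$, the rates $\lambda<1/m$ with denominator prime to $p$ are cofinal. So $\rho\otimes\Z_{(p)}$ is an equivalence by (i), for every $p$.

(iii) This follows from (ii) and the inclusions $z^q_{<1/(m+1)}\subset z^q_{1/(m+1)}\subset z^q_{<1/m}$.
\end{proof}

\begin{cor}\label{cors}
Let $R$ be smooth over a Dedekind domain or a field.
\begin{enumerate}
\item[(i)] There is a natural convergent spectral sequence
\[H_n(z^q_{<1/m}(R))\Longrightarrow\pi_n\TR^{\langle m\rangle}(R).\]
For $m=1$ it converges to $\THH_n(R)$.
\item[(ii)] $H_n(z^q_{<1/m}(R))=0$ unless $q-1\le n\le2q-2$.
\item[(iii)] For every prime $p$ we have $z^{i+1}_{<1}(R)^\wedge_p\simeq\mathcal N^i\widehat\Delta_R\{i\}[2i]$, the shifted $i$-th Nygaard graded piece of the absolute prismatic cohomology of $R^\wedge_p$.
\item[(iv)] Let $\sO$ be the ring of integers of a number field, with different $\mathfrak d$. For $q\ge2$,
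\[H_n(z^q_{<1}(\sO))\cong\begin{cases}\mathfrak d^{-1}/(q-1)\sO&\text{if }n=2q-3,\\0&\text{else.}\end{cases}\]
\item[(v)] There is an isomorphism of pro-groups
\[\{\Th^q(R,n;m)\}_m\cong\{H^{2q-n}_{\rm mot}(R[t]/t^{m+1},(t);\Z(q))\}_m.\]
Thus the additive Chow groups form the $E_2$-page of the motivic spectral sequence for the pro-groups $\{K_n(R[t]/t^{m+1},(t))\}_m$.
\end{enumerate}
\end{cor}

\begin{proof}
Parts (i), (ii) and (v) follow from \ref{main}, \ref{propT} and \ref{mot}(M1). Part (iii) follows from \ref{propT}(ii) and the description of $\gr^i\THH(R;\Z_p)$ in \cite[Theorem 1.12]{BMS19}. For (iv), the filtration on $\THH(\sO)$ is $\tau_{\ge2i-1}$ by \cite[Corollary 1.4]{Mo20}. By \cite{LM00}, $\THH_{2i-1}(\sO)\cong\mathfrak d^{-1}/i\sO$ and $\THH_{2i}(\sO)=0$ for $i\ge1$.
\end{proof}

\begin{rmk}
The integer $e$ was inverted only for the covering $\pi$ in \ref{termwise}. If $m+1$ is a unit in $R$, then it is a unit in $\W_m(R)$. In that case \ref{witt} and \ref{main}(i) compute $\Th^q(R,n;m)$ integrally.
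\end{rmk}

\appendix
\section{Cubical Objects and Motivic Cohomology}

\begin{para}\label{cubes}
A \emph{precubical} object of the derived $\infty$-category of $\Z$ is a diagram $n\mapsto C_n$ with face maps $\partial_i^0,\partial_i^1$. Let $N_n$ be the total fibre of the cube formed by the $\partial^0_i$. The $\partial_i^1$ make $N_\bullet$ an augmented semisimplicial object, and $\Tot C$ denotes its total complex.

For a cubical group this is the usual complex modulo degenerate elements. If all face maps are equivalences, then $\Tot C\simeq C_0$. If the $\pi_jC_\bullet$ extend to cubical groups, there is a spectral sequence $H_n(\pi_jC_\bullet)\Rightarrow\pi_{n+j}\Tot C$.

A map of towers is a \emph{pro-equivalence} if each homotopy group of its cone is pro-zero. A family of such maps is \emph{uniform} if the indices witnessing this can be chosen independently of the member of the family. Our precubical objects are uniformly bounded below, so $\Tot$ preserves termwise pro-equivalences.

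A cubical object of an abelian category is \emph{extended} if it is also functorial for permutations of the coordinates, for $y\mapsto1-y$, and for the multiplication $\square^2\to\square$. Its complex is then homotopy equivalent to the subcomplex of elements all of whose faces vanish, except possibly one specified face \cite[Lemma 1.6]{Le09}. In particular, homology classes are represented by elements all of whose faces vanish.
\end{para}

\begin{para}\label{mot}
Let $\Z(q)^{\rm mot}$ be the motivic complex of Bouis \cite{Bo24}, which extends that of \cite{EM23}, and let $E^q=\Z(q)^{\rm mot}[2q]$. We use the following results.
\begin{enumerate}
\item[(M1)] The $E^q$ are finitary Nisnevich sheaves, and they are the graded pieces of a multiplicative filtration on $K$-theory. There is a multiplicative trace $E^q\to\gr^q\TC$. It is an equivalence on the relative terms of a nilpotent ideal \cite{Bo24}.
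\item[(M2)] On ind-smooth $\Lambda$-schemes, $E^q$ is the Zariski sheafification of Bloch's cycle complex \cite[Theorem A]{BK25}, with its functoriality by pull-back of cycles in good position. So the classical theory applies (\cite{Le01}, \cite{Le06}, \cite{Ge04}, \cite{Sp18}):
\begin{itemize}
\item $E^q$ is connective and $\A^1$-invariant, has Gysin sequences, and is $q$-connective on local rings.
\item If $Z\subset Y$ has codimension at least $q$, then $E^q_Z(Y)$ is the group of codimension $q$ cycles supported on $Z$. This defines the cycle class, compatibly with faces.
\item If $\Lambda$ is local, the cycle class map $z^q(Y,\bullet)\to\Tot E^q(Y\times\square^\bullet)\simeq E^q(Y)$ is an equivalence for $Y$ smooth, or a limit of smooth schemes along affine \'etale maps.
\end{itemize}
\item[(M3)] For every local ring $A$ we have $\tau_{\ge q}E^q(A)\simeq\colim_{P\to A}E^q(P)$, where $P$ runs through the smooth $\Z$-algebras \cite[Theorem D]{Bo25}.
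\end{enumerate}
\end{para}

\end{document}
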